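# Ergodicity and Krieger's type of nonsingular Bernoulli actions with arbitrary marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that every nonsingular Bernoulli action of a countably infinite amenable group is weakly mixing on its conservative part. Nothing is assumed about the base space or the marginals. The conservative part is described explicitly, and the associated flow is identified with that of the finite permutations of the coordinates. The ergodicity theorem also holds for the Poisson Bernoulli actions of unimodular amenable locally compact groups. For free groups the picture is different: $\mathbb F_\infty$ has conservative non-ergodic Bernoulli actions on two symbols, and every ergodic flow is the associated flow of a Bernoulli action of $\mathbb F_\infty$ on two symbols.

## 0. Introduction

This paper deals with two basic questions about nonsingular Bernoulli actions. Does conservativeness imply ergodicity? Which orbit structures can occur? We first recall the two constructions that go under this name.

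- **(I)** Let $G$ be a countably infinite group and let $(\mu_g)_{g\in G}$ be equivalent probability measures on a standard Borel space $B$. Then $G$ acts on $(B^G,\bigotimes_g\mu_g)$ by $(gx)_h=x_{g^{-1}h}$.
- **(II)** Let $G$ be a non-compact locally compact second countable group and let $T$ be a free totally dissipative nonsingular $G$-action on a non-atomic $\sigma$-finite standard measure space. Then $G$ acts on the configurations of the Poisson process by the suspension $T^*$ [Da2, §7].

In both cases the resulting action is required to be nonsingular.

Every amenable $G$ has weakly mixing Bernoulli actions of all Krieger types. This was proved in [BeVa1] and [DaKo] for countable groups, and by Danilenko [Da2, Theorem D] for locally compact ones. These actions are specially designed. For a general Bernoulli action, ergodicity has been deduced from conservativeness in the following situations:

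- $G$ is countable amenable and the densities $d\mu_g/d\mu_e$ satisfy a boundedness condition ([Ko], [Da1], [BeVa1]);
- $G$ is abelian and $B=\{0,1\}$ (Björklund, Kosloff and Vaes [BjKoVa, Theorem A]);
- $G=\mathbb Z$ and $B$ is arbitrary (Berendschot and Vaes [BeVa2, Theorem A]);
- the action belongs to a special class of Poisson suspensions (Avraham-Re'em and Peterzil [AvPe2, §8]).

We settle the question for all countable amenable groups. Recall that a nonsingular action is *weakly mixing* if its product with every ergodic probability preserving action is ergodic.

**Theorem A.** *Let $G$ be a countably infinite amenable group. Suppose that the nonsingular Bernoulli action on $(B^G,\bigotimes_g\mu_g)$ is not totally dissipative, and put*
$$B_0:=\Big\{b\in B\ \Big|\ \sum_{g\in G}\frac{d\mu_g}{d\mu_e}(b)=\infty\Big\}.$$
*Then the conservative part is $B_0^G$, and the action on it is weakly mixing. In particular, every conservative Bernoulli action of $G$ is weakly mixing.*

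**Theorem B.** *Let $G$ and $T$ be as in (II), with $G$ unimodular and amenable. Suppose that $T^*$ is nonsingular and not totally dissipative. Then there is a largest $T$-invariant set $N$ of finite measure. The conservative part of $T^*$ consists of the configurations with no particle in $N$, and $T^*$ is weakly mixing on it.*

Thus, if $T$ has no invariant set of finite positive measure, then $T^*$ is either totally dissipative or weakly mixing.

The next theorem shows that the associated flow does not depend on how the marginals are arranged along the group. Let $\mathcal S$ be the group of finite permutations of the coordinates of $B^G$.

**Theorem C.** *In the setting of Theorem A, the actions of $G$ and of $\mathcal S$ on $B_0^G$ have the same associated flow. This flow does not change when the $G$-action is multiplied by an ergodic probability preserving action.*

Krengel asked whether a Bernoulli shift on two symbols can be of type $II_\infty$. This was answered for abelian groups in [BjKoVa]. We obtain the answer for all amenable groups.

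**Corollary D.** *A countably infinite amenable group has an ergodic Bernoulli action of type $II_\infty$ on two symbols if and only if it is locally finite.*

For non-amenable groups, [BjKoVa] and [BeVa1] prove weak mixing under boundedness and strong recurrence assumptions. We show that ergodicity can fail in general. Moreover, while the associated flow of a Bernoulli shift of $\mathbb Z$ must be infinitely divisible [BeVa2], there is no restriction at all for the free group $\mathbb F_\infty$ of countably infinite rank.

**Theorem E.** *Consider the free conservative amenable nonsingular Bernoulli actions of $\mathbb F_\infty$ on $\{0,1\}^{\mathbb F_\infty}$.*

1. *There is such an action whose $\sigma$-algebra of invariant sets is non-atomic.*
2. *Every ergodic nonsingular flow is the associated flow of an ergodic action of this kind.*

By the classification of injective factors (Connes, Krieger, Haagerup), it follows that every injective factor of type $II_\infty$ or $III$ with separable predual is the crossed product of a Bernoulli action on two symbols.

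We now describe the proofs. Following [Ko], [Da1] and [BjKoVa], we use a Hopf argument to show that $G$-invariant functions are invariant under local rearrangements of the configuration. This requires comparing $\mu_{gh}$ with $\mu_g$ for fixed $h$ and large $g$. Nonsingularity only compares $\mu_{hg}$ with $\mu_g$, which is why commutativity enters [BjKoVa]. The right shift can indeed be singular for amenable groups [AvKo].

Our main new tool is a Poincaré inequality (Theorem 2.1). It implies that the marginals are nearly constant on each ball of the Kakutani cocycle, and it may be viewed as a quantitative relative of the "bounded or proper" theorem of Peterson and Thom [PeTh]. The errors it leaves are only square integrable. A second idea (Proposition 3.2) disposes of them: by recurrence, a defect that occurs in one window also occurs in two windows simultaneously.

For Theorem E we build an increasing sequence of totally dissipative Bernoulli actions. Each new free generator glues two prescribed cylinders together and does almost nothing else.

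Section 1 contains preliminaries. The Poincaré inequality is proved in Section 2, and the Hopf argument is given in Section 3. Theorems A and B are proved in Section 4, and Theorem C and Corollary D in Section 5. Section 6, which is independent of Sections 2–5, is devoted to Theorem E.

## 1. Definitions and preliminaries

Throughout, $G$ is a non-compact unimodular locally compact second countable group with identity $e$. The Haar measure of $A\subset G$ is denoted by $|A|$. Null sets are ignored.

### Hopf decomposition and Maharam extension

Let $G$ act nonsingularly on a standard finite measure space $(Z,m)$, and let $w(g,z)=\frac{dm\circ g}{dm}(z)$ be a strict version of the Radon–Nikodym cocycle. The *conservative part* is $\{z\mid\int_Gw(g,z)\,dg=\infty\}$. The *Maharam extension* is the action
$$g(z,t)=(gz,\ t+\log w(g,z))$$
on $Z\times\mathbb R$. The *associated flow* is the action of $\mathbb R$ on $L^\infty(Z\times\mathbb R)^G$ by translations in $t$. Its fixed point algebra is $L^\infty(Z)^G$.

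**Fact 1.1** (see [AvPe1]).

1. *The action is totally dissipative outside the conservative part.*
2. *If $A$ lies in the conservative part, then $|\{g\mid gz\in A\}|=\infty$ for a.e. $z\in A$.*
3. *The Maharam extension of a conservative action is conservative.*

### Profiles

We treat (I) and (II) together. In case (I), put $\kappa:=\mu_e$ and $\psi(g,b):=\sqrt{\frac{d\mu_g}{d\kappa}(b)}$. In case (II), identify $T$ with the left translations on
$$(G\times B,\mu),\qquad d\mu=\psi(g,b)^2\,dg\,d\kappa(b),$$
where $\psi>0$ and $\kappa$ is $\sigma$-finite [Da2, §7].

In both cases $(X,\mathbb P)$ denotes the Bernoulli space, $\omega$ its Radon–Nikodym cocycle and $\mathcal C$ its conservative part. For a Borel set $V\subset G$, let $x_V\in X_V$ be the part of $x$ lying over $V$. We write $\psi(g):=\psi(g,\cdot)$ and $\psi^g(h):=\psi(gh)$. The norms of $L^2(B,\kappa)$ and $L^2(V\times B,dg\,d\kappa)$ are denoted by $\|\cdot\|$ and $\|\cdot\|_V$.

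By [Ka] and [DaKoRo], nonsingularity means that
$$c(g):=\|\psi^g-\psi\|_G<\infty\quad\text{for all }g\in G.$$
The map $g\mapsto\psi^{g^{-1}}-\psi$ is a measurable, hence continuous, cocycle. So $c$ is continuous, symmetric and subadditive. For compact $V$,
$$\int_V\int_V\|\psi(h)-\psi(h')\|^2\,dh\,dh'\le\int_{VV^{-1}}c(g)^2\,dg<\infty.\tag{1-1}$$

A *profile* is a non-negative measurable function $\varphi$ on $G\times B$, with $\|\varphi(h)\|=1$ for all $h$ in case (I). It defines a product law or a Poisson law in the same way as $\psi$ does. It is *constant* if it does not depend on $h$.

**Fact 1.2** ([Ka], [Ta]). *If $\|\varphi-\psi\|_V<\infty$, then the law on $X_V$ defined by $\varphi$ is absolutely continuous with respect to the one defined by $\psi$. Let $\Phi_V(\varphi)$ be the square root of the density. Then $\mathbb E[\Phi_V(\varphi)\Phi_V(\varphi')]$ equals*
$$\prod_{h\in V}\big(1-\tfrac12\|\varphi(h)-\varphi'(h)\|^2\big)\ \text{ in case (I)},\qquad e^{-\|\varphi-\varphi'\|_V^2/2}\ \text{ in case (II)}.$$

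In both cases it follows that
$$\|\Phi_V(\varphi)-\Phi_V(\varphi')\|_2\le\|\varphi-\varphi'\|_V,\qquad \mathbb E\,\Phi_V(\varphi)\le e^{-\|\varphi-\psi\|_V^2/2}.\tag{1-2}$$
We have $\sqrt{\omega(g,\cdot)}=\Phi_G(\psi^g)$. Also $\Phi_{V\sqcup V'}=\Phi_V\Phi_{V'}$, and the two factors are independent.

### Swaps

Let $V$ be compact. In case (I), a *swap* over $V$ is a transposition of two coordinates in $V$. In case (II), take $k\in G$ and a Borel set $A$ such that $A$ and $kA$ are disjoint subsets of $V\times B$. The corresponding *swap* moves the particles in $A$ by $k$ and those in $kA$ by $k^{-1}$.

A swap preserves the law on $X_V$ of every constant profile. By (1-1) and Fact 1.2, the law of $x_V$ is equivalent to the law of the constant profile $\psi(h_0)$ for a.e. $h_0$. Hence swaps are $\mathbb P$-nonsingular involutions.

### Two more facts

**Fact 1.3** ([KyPeVa, Theorem C and the remark after Corollary E]). *If $G$ is amenable, then every continuous cocycle into the regular representation on $L^2(G)$ is a limit of coboundaries, uniformly on compact sets.*

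In case (II), put $\nabla_\xi F(x):=F(x+\delta_\xi)-F(x)$ for $\xi\in G\times B$.

**Fact 1.4** ([LaPe, Chapters 4 and 18]). *The preimage of a $\mathbb P$-null set under $(x,\xi)\mapsto x+\delta_\xi$ is $\mathbb P\otimes\mu$-null. For $F\in L^2(\mathbb P)$, the symmetric kernels $f_n(\xi_1,\dots,\xi_n):=\mathbb E\,\nabla_{\xi_1}\cdots\nabla_{\xi_n}F$ belong to $L^2(\mu^{\otimes n})$, and $F$ is the sum over $n\ge0$ of the multiple Wiener–Itô integrals of $f_n/n!$.*

## 2. A Poincaré inequality on amenable groups

In Sections 2–5, $G$ is amenable. The point of the next theorem is that its right-hand side is an integral over $S$, whereas (1-1) would require $S^2$.

**Theorem 2.1.** *For every symmetric compact set $S\subset G$,*
$$\int_S\int_S\|\psi(s)-\psi(s')\|^2\,ds\,ds'\le10\int_Sc(s)^2\,ds.\tag{2-1}$$

*Proof.* Assume that $|S|>0$. Expanding $\psi-\psi(h_0)$ in an orthonormal basis of $L^2(B,\kappa)$, we reduce (2-1) to the same inequality for an arbitrary measurable $\psi:G\to\mathbb R$ with $c_\psi(g):=\|\psi^g-\psi\|_2<\infty$ for all $g$.

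By Fact 1.3, there are $\psi^{(j)}\in L^2(G)$ with $c_{\psi-\psi^{(j)}}\to0$ uniformly on compact sets. Both sides of (2-1) are squares of seminorms, and by (1-1) both tend to $0$ on $\psi-\psi^{(j)}$. So we may assume that $\psi\in L^2(G)$.

Let $L_s\xi(h):=\xi(sh)$. Let $\mathcal M$ be the von Neumann algebra generated by these operators and let $\operatorname{Tr}$ be its Plancherel trace. A projection $p\in\mathcal M$ of finite trace is the left convolution with an $L^2$-function of squared norm $\operatorname{Tr}p$. Hence every $\xi$ in the range of $p$ is continuous, and
$$|\xi(e)|^2\le\operatorname{Tr}(p)\,\|\xi\|_2^2.\tag{2-2}$$

The operator $Q:=|S|^{-1}\int_SL_s\,ds$ is a self-adjoint contraction with $\operatorname{Tr}Q^2=1/|S|$. Its spectral projection $P$ for the interval $(\frac12,1]$ therefore satisfies $\operatorname{Tr}P\le4/|S|$. Put
$$\psi_1:=P\psi,\qquad\psi_2:=\psi-\psi_1,\qquad E_i:=2\langle(1-Q)\psi_i,\psi_i\rangle.$$
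Then $E_1+E_2=|S|^{-1}\int_Sc_\psi(s)^2ds$ and $\|\psi_2\|_2^2\le E_2$.

The range projection of $(L_s-1)P$ is equivalent in $\mathcal M$ to a subprojection of $P$. Thus (2-2) gives
$$|\psi_1(s)-\psi_1(e)|^2\le\frac4{|S|}\|L_s\psi_1-\psi_1\|_2^2.$$
Integrating over $S$, we get $\int_S|\psi_1(s)-\psi_1(e)|^2ds\le4E_1$. Consequently,
$$\int_S|\psi(s)-\psi_1(e)|^2\,ds\le\big(2\sqrt{E_1}+\sqrt{E_2}\big)^2\le5(E_1+E_2).$$
The left-hand side of (2-1) equals $2|S|\min_a\int_S|\psi(s)-a|^2ds$, and the theorem follows. ∎

For integers $n\ge1$, let $D_n:=\{g\mid c(g)\le n\}$. Let $n(g)$ be the least $n$ with $g\in D_n$.

**Corollary 2.2.** *There are constant profiles $\lambda_n$ with the following properties. For every compact $V\subset G$, the function $\delta_V(g):=\|\psi^g-\lambda_{n(g)}\|_V$ satisfies*
$$\int_G\delta_V(g)^2e^{-c(g)^2/4}\,dg<\infty,\tag{2-3}$$
*and there is a constant $C_V$ such that*
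$$\mathbb E\,\Phi_{G\setminus V}(\psi^g)\le C_Ve^{-c(g)^2/3}\quad\text{for all }g\in G.\tag{2-4}$$

*Proof.* We first find $\lambda_n$ with
$$\int_{D_n}\|\psi(g)-\lambda_n\|^2\,dg\le10n^2.\tag{2-5}$$
Take symmetric compact sets $S_j$ increasing to $D_n$. If $|D_n|<\infty$, then (2-1) holds for $D_n$ by monotone convergence, and a suitable value of $\psi$ serves as $\lambda_n$. If $|D_n|=\infty$, use (2-1) to choose $g_j$ with $\int_{S_j}\|\psi(g)-\psi(g_j)\|^2dg\le10n^2$. Since $|S_j|\to\infty$, the sequence $\psi(g_j)$ is Cauchy, and its limit satisfies (2-5).

Let $V\subset D_r$. Then $D_nh\subset D_{n+r}$ for $h\in V$, and (2-5) gives $|D_n|\,\|\lambda_n-\lambda_{n+r}\|^2\le40(n+r)^2$. Hence there is a constant $a_V>0$ such that
$$\int_{D_n}\|\psi^g-\lambda_n\|_V^2\,dg\le100|V|(n+r)^2\le a_Vn^2\quad\text{for all }n.\tag{2-6}$$
This implies (2-3).

Next, fix a compact set $K$ with $|K|\ge16a_V$, say $K\subset D_l$. Given $g$, let $n:=n(g)+l$. Both $K$ and $Kg$ lie in $D_n$. By (2-6), there are $k,k'\in K$ with
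$$\|\psi^{kg}-\lambda_n\|_V\le n/4,\qquad\|\psi^{k'}-\lambda_n\|_V\le n/4.$$
Since $\|\psi^{kg}-\psi^g\|_G=c(k)\le l$ and $c(k')\le l$, we obtain
$$\|\psi^g-\psi\|_V\le2l+n/2\le c(g)/2+3l.$$
Therefore $\|\psi^g-\psi\|^2_{G\setminus V}\ge c(g)^2-(c(g)/2+3l)^2$, and (2-4) follows from (1-2). ∎

## 3. Invariance under swaps

Suppose that $\mathbb P(\mathcal C)>0$, and fix a probability preserving $G$-space $(Y,\eta)$. We equip the Maharam extension $X\times Y\times\mathbb R$ with the probability measure $m:=\mathbb P\otimes\eta\otimes\frac12e^{-|t|}dt$. Its Radon–Nikodym cocycle at $z=(x,y,t)$ is
$$w(g,z)=\omega(g,x)\,e^{|t|-|t+\log\omega(g,x)|}\le e^{|t|}\omega(g,x).\tag{3-1}$$
By Fact 1.1(3) and (3-1), its conservative part is $Z:=\mathcal C\times Y\times\mathbb R$.

Put $W_z(A):=\int_Aw(g,z)\,dg$. For a.e. $z\in Z$, this is an infinite Radon measure on $G$, and $W_{kz}(A)=W_z(Ak)/w(k,z)$. Fix a left Følner sequence $(I_j)$ of compact sets and define probability measures on $G$ by
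$$q_j^z(A):=\frac1{|I_j|}\int_{I_j}\frac{W_z(A\cap I_jh^{-1})}{W_z(I_jh^{-1})}\,dh.$$
Averages of this kind were introduced for countable groups in [BjKoVa, §4]. Let $M_j$ be the measure $dm(z)\,dq_j^z(g)$ on $Z\times G$.

**Lemma 3.1.**

1. *$|q_j^{kz}(Ak^{-1})-q_j^z(A)|\le|kI_j\triangle I_j|/|I_j|$.*
2. *$M_j$ is invariant under $(z,g)\mapsto(gz,g^{-1})$.*
3. *For a.e. $z\in Z$, we have $q_j^z(A)\to0$ whenever $W_z(A)<\infty$.*
4. *If $E\subset Z\times G$ and $\int_E\sqrt w\,dm\,dg<\infty$, then $M_j(E)\to0$.*

*Proof.* For (1), substitute $h=kh'$ in the definition of $q_j^{kz}$.

Write $W:=W_z(I_jh^{-1})$. The measure $M_j$ is the projection of the measure $N_j$ on triples $(z,g,h)$ with density
$$\frac{1_{I_j}(h)\,1_{I_j}(gh)\,w(g,z)}{|I_j|\,W}.$$
The involution $(z,g,h)\mapsto(gz,g^{-1},gh)$ has Jacobian $w$, because $G$ is unimodular. It replaces $w$ by $1/w$ and $W$ by $W/w$. So it preserves $N_j$, which gives (2).

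For compact $K$, the mean of $W_z(K\setminus I_jh^{-1})$ over $h\in I_j$ is at most $W_z(K)\sup_{g\in K}|gI_j\triangle I_j|/|I_j|$, which tends to $0$. Since $W_z(G)=\infty$, for every $L$ the proportion of $h\in I_j$ with $W<L$ tends to $0$. This proves (3).

It also gives $N_j(W<L)\to0$ and, by symmetry, $N_j(W<Lw)\to0$. Outside these two sets $w/W\le\sqrt w/L$. Hence $\limsup_jM_j(E)\le L^{-1}\int_E\sqrt w$ for every $L$, and (4) follows. ∎

Call a Borel set $E\subset X\times G$ *negligible* if $M_j\{(z,g)\mid(x,g)\in E\}\to0$. By (3-1) and Lemma 3.1(4), this is so whenever $\int_E\sqrt\omega\,d\mathbb P\,dg<\infty$. For sets that depend on a bounded window, a weaker condition suffices.

**Proposition 3.2.** *Let $V$ be compact and let $E\subset X_V\times G$ be Borel. Put $\beta(g):=\mathbb E[1_E(x_V,g)\Phi_V(\psi^g)]$. If*
$$\int_G\beta(g)^2e^{-c(g)^2/4}\,dg<\infty,$$
*then $E$, regarded as a subset of $X\times G$, is negligible.*

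*Proof.* For $k\in G$, let $E^k:=\{(x,g)\mid((kx)_V,gk^{-1})\in E\}$. This set depends on $x$ only through $x_{k^{-1}V}$. Call $k$ and $l$ *separated* if $k^{-1}V\cap l^{-1}V=\emptyset$.

*Claim.* If $k$ and $l$ are separated, then $E^k\cap E^l$ is negligible.

If $x$ has profile $\psi^g$, then $kx$ has profile $\psi^{gk^{-1}}$. Hence, for $f\ge0$,
$$\mathbb E\big[f((kx)_V)\,\Phi_{k^{-1}V}(\psi^g)\big]=\mathbb E\big[f(x_V)\,\Phi_V(\psi^{k^{-1}})\,\Phi_V(\psi^{gk^{-1}})\big].$$
Let $E^k_L$ be the part of $E^k$ where $\Phi_V(\psi^{k^{-1}})(kx)\le L$. Split $\sqrt{\omega(g,\cdot)}$ into the independent factors over $k^{-1}V$, over $l^{-1}V$ and over the rest of $G$. By (2-4),
$$\int_{E^k_L\cap E^l_L}\sqrt\omega\,d\mathbb P\,dg\le\mathrm{const}\cdot L^2\int_G\beta(gk^{-1})\,\beta(gl^{-1})\,e^{-c(g)^2/3}\,dg.$$
The right-hand side is finite by the Cauchy–Schwarz inequality and the subadditivity of $c$. So $E_L^k\cap E^l_L$ is negligible. The truncation depends only on $x$, and every $M_j$ projects onto $m\restriction Z$. Letting $L\to\infty$ proves the claim.

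Let $b_j(z):=q_j^z\{g\mid(x_V,g)\in E\}$, and let $b$ be a weak\* limit point of $(b_j)$ in $L^\infty(Z)$. We have to show that $b=0$. By Lemma 3.1(1),
$$q_j^z\{g\mid(x,g)\in E^k\}=b_j(kz)+o(1).$$
The claim therefore implies that $\sum_{i=1}^rb(k_iz)\le1$ a.e. whenever $k_1,\dots,k_r$ are pairwise separated. By Fubini's theorem, for a.e. $z$ this holds for almost all such tuples.

Suppose that $A:=\{b>1/r\}$ has positive measure. By Fact 1.1(2), for a.e. $z\in A$ the set $\{k\mid kz\in A\}$ has infinite Haar measure. The pairwise separated $r$-tuples of its elements then form a set of positive measure, a contradiction. ∎

For a swap $\sigma$, write $\sigma':=d\mathbb P\circ\sigma/d\mathbb P$ and $\widetilde\sigma(x,y,t):=(\sigma x,y,t+\log\sigma'(x))$.

**Theorem 3.3.** *Every swap $\sigma$ preserves $\mathcal C$, and $F\circ\widetilde\sigma=F$ for every $F\in L^\infty(Z)^G$.*

*Proof.* Let $\sigma$ be a swap over $V$ and let $U\xi:=\sqrt{\sigma'}\,\xi\circ\sigma$ be its Koopman operator. Since $U$ fixes each $\Phi_V(\lambda_n)$, (1-2) gives
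$$\|U\Phi_V(\psi^g)-\Phi_V(\psi^g)\|_2\le2\delta_V(g).$$
Put
$$\vartheta(x,g):=\log\frac{\sigma'(x)\,\omega(g,\sigma x)}{\omega(g,x)}=2\log\frac{U\Phi_V(\psi^g)}{\Phi_V(\psi^g)}(x).$$
Fix $\epsilon>0$. For $E:=\{|\vartheta|>\epsilon\}$ we have $\beta(g)\le2\delta_V(g)/(1-e^{-\epsilon/2})$. So $E$ is negligible by (2-3) and Proposition 3.2. In other words, for $A_x:=\{g\mid|\vartheta(x,g)|\le\epsilon\}$,
$$q_j^z(A_x)\to1\quad\text{in measure on }Z.\tag{3-2}$$

We have
$$g\widetilde\sigma z=\big(g\sigma x,\ gy,\ t+\log\omega(g,x)+\vartheta(x,g)\big).\tag{3-3}$$
By (3-1), there is $r(z)>0$, independent of $g$, such that
$$e^{-2\epsilon}\le\frac{w(g,\widetilde\sigma z)}{r(z)\,w(g,z)}\le e^{2\epsilon}\quad\text{for }g\in A_x.\tag{3-4}$$
By (3-2) and Lemma 3.1(3), $W_z(A_x)=\infty$ for a.e. $z\in Z$. Then (3-4) gives $\widetilde\sigma z\in Z$. As $\sigma$ is an involution, it preserves $\mathcal C$.

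Since $A_{\sigma x}=A_x$, we also have $q_j^{\widetilde\sigma z}(A_x)\to1$ in measure. By (3-4), the normalized restrictions of $W_z$ and $W_{\widetilde\sigma z}$ to $A_x\cap I_jh^{-1}$ differ by at most $e^{4\epsilon}-1$ in the total variation norm. As $\epsilon$ is arbitrary,
$$\|q_j^z-q_j^{\widetilde\sigma z}\|\to0\quad\text{in measure}.\tag{3-5}$$

Put $\Theta_jf(z):=\int f(gz)\,dq_j^z(g)$. Let $f$ be bounded, uniformly Lipschitz in $t$, and dependent on $x$ only through $x_K$ for a compact set $K$. If $g\notin KV^{-1}$, then $(g\sigma x)_K=(gx)_K$. So (3-2), (3-3), (3-5) and Lemma 3.1(3) give
$$\Theta_jf\circ\widetilde\sigma-\Theta_jf\to0\quad\text{in measure}.$$
On the other hand, $\Theta_jF=F$, so Lemma 3.1(2) yields $\|\Theta_jf-F\|_1\le\|f-F\|_1$ for all $j$. Such functions $f$ are dense in $L^1(Z,m)$ and $\widetilde\sigma$ is nonsingular. Hence $F\circ\widetilde\sigma=F$. ∎

## 4. Ergodicity of Bernoulli actions of amenable groups

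*Proof of Theorem A.* Write $p_h:=d\mu_h/d\kappa=\psi(h)^2$.

*Claim A.* $\mathcal C\subset B_0^G$.

Let $B':=\{\sum_hp_h\le L\}$. By the Borel–Cantelli lemma, a.e. $x$ has only finitely many coordinates in $B'$. So $\mathcal C\cap\{x_e\in B'\}$ is null by Fact 1.1(2). Since $L$ is arbitrary and $\mathcal C$ is invariant, the claim follows.

*Claim B.* $\sum_h\min(p_h(u),p_h(u'))=\infty$ for a.e. $(u,u')\in B_0^2$.

Suppose that the sum is bounded on a set $N\subset B_0^2$ of positive measure. Every non-null subset of $B_0$ almost surely contains infinitely many coordinates of $x$. Thus, almost surely, some $x_a$ has a non-null section $N_{x_a}$. Conditionally on such an $x_a$, some other coordinate almost surely lies in that section.

Hence there are $a\ne a'$ and $L$ such that
$$A:=\{x\mid(x_a,x_{a'})\in N,\ p_a(x_a)\le L,\ p_{a'}(x_{a'})\le L\}$$
meets $\mathcal C$ in positive measure. In particular, $E:=A\times G$ is not negligible.

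Take $V:=\{e,a,a'\}$. The function $\beta$ of Proposition 3.2 satisfies
$$\beta(g)\le L\int_N\psi(ga)\otimes\psi(ga')\,d\kappa^{\otimes2}\le L\int_N\psi(g)\otimes\psi(g)\,d\kappa^{\otimes2}+4L\,\delta_V(g).$$
Since $p_g(u)p_g(u')\le\min(p_g(u),p_g(u'))\,(p_g(u)+p_g(u'))$, the Cauchy–Schwarz inequality gives
$$\Big(\int_N\psi(g)\otimes\psi(g)\,d\kappa^{\otimes2}\Big)^2\le2\int_N\min(p_g(u),p_g(u'))\,d\kappa^{\otimes2}.$$
The right-hand side is summable over $g$. By (2-3) and Proposition 3.2, $E$ is negligible, a contradiction.

*Claim C.* Every $\mathcal S$-invariant $F\in L^\infty(X)$ is constant on $B_0^G$.

This is a zero-one law of Hewitt–Savage type (cf. [AlPi]). Let $f\in L^2(X)$ depend on a finite set of coordinates $V\ni e$. By Claim B, there are symmetric Borel functions $\pi_h$ on $B^2$, for $h\notin V$, with
$$0\le\pi_h(u,u')\le\min(p_h(u),p_h(u')),\qquad\sum_h\pi_h=1_{B_0^2}.$$
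Put $R_h(x):=\pi_h(x_e,x_h)/p_h(x_h)$ and $R:=\sum_hR_h$. Given $x_e$, the $R_h$ are independent, take values in $[0,1]$ and have total mean at most $1$. So $\mathbb ER^2\le2$.

The measure $R_h\,d\mathbb P$ is invariant under the transposition $\sigma_h$ of $e$ and $h$. Displaying the coordinate $x_e$ as the first argument of $f$, we obtain
$$\begin{aligned}\int_{B_0^2}\mathbb E|f(u,\cdot)-f(u',\cdot)|\,d\kappa^{\otimes2}&=\sum_h\mathbb E\big[R_h\,|f-f\circ\sigma_h|\big]\\&\le2\,\mathbb E\big[R\,|f-F|\big]\le2\sqrt2\,\|f-F\|_2.\end{aligned}$$
Letting $f\to F$, we see that $F$ does not change when $x_e$ varies within $B_0$. By $\mathcal S$-invariance the same holds for every coordinate. Now $\mathbb P(B_0^G)>0$ by Claim A, and $\mathbb P$ conditioned on $B_0^G$ is a product measure. Kolmogorov's zero-one law proves the claim.

By Theorem 3.3, Claim C applies to $1_{\mathcal C}$. Hence $\mathcal C=B_0^G$. If $F\in L^\infty(\mathcal C\times Y)^G$, then Claim C also applies to $F(\cdot,y)$, extended by zero, for a.e. $y$. So $F$ is an invariant function of $y$ alone, and it is constant when $Y$ is ergodic. ∎

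*Proof of Theorem B.* Put
$$B_0:=\Big\{b\ \Big|\ \int_G\psi(g,b)^2dg=\infty\Big\},\qquad N:=G\times(B\setminus B_0),\qquad X^0:=\{x\mid x(N)=0\}.$$
The set $N$ contains every invariant set of finite measure, and it is a countable union of such sets.

If $\mu(G\times B')<\infty$, then a.e. $x$ has finitely many particles in $G\times B'$. For compact $V$, the configuration $gx$ then has a particle in $V\times B'$ only for $g$ in a compact set. By Fact 1.1(2), $\mathcal C\subset X^0$. Hence $e^{-\mu(N)}=\mathbb P(X^0)>0$, that is, $\mu(N)<\infty$.

Let $F\in L^\infty(\mathcal C\times Y)^G$, extended by zero to $X\times Y$. By Theorem 3.3, $F$ is invariant under every swap. Fix $k\ne e$ and $\epsilon>0$. Since $\mu$ is non-atomic, $G\times B$ splits into countably many sets $A$, each with relatively compact projection to $G$, such that $kA\cap A=\emptyset$ and $\mu(A\cup kA)<\epsilon$.

If $\xi\in A$ and $x(A\cup kA)=0$, the corresponding swap sends $x+\delta_\xi$ to $x+\delta_{k\xi}$. The condition on $x$ has probability greater than $e^{-\epsilon}$. As $\epsilon$ is arbitrary, Fact 1.4 gives
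$$F(x+\delta_{k\xi},y)=F(x+\delta_\xi,y)\quad\text{for a.e. }(x,\xi,y).$$

Consider the kernels $f_n(\xi_1,\dots,\xi_n;y)$ of $F(\cdot,y)$. By the last identity and Fact 1.4, they are invariant under $\xi_1\mapsto k\xi_1$ for every $k$. So they do not depend on the $G$-coordinate of $\xi_1$. Being square integrable, they vanish for $\xi_1\in G\times B_0$. By symmetry they are supported on $N^n$.

Therefore $F$ depends only on $y$ and on the restriction of $x$ to $N$. On $X^0\times Y$ it is a function of $y$ alone. Taking $F=1_{\mathcal C}$ gives $\mathcal C=X^0$, and taking $Y$ ergodic gives weak mixing. ∎

## 5. Krieger's type

In this section we are in the setting of Theorem A. The group $\operatorname{Aut}(X,\mathbb P)$ carries the weak topology, that is, the strong operator topology on the Koopman operators.

**Proposition 5.1.** *Every $k\in G$ belongs to the closure of $\mathcal S$ in $\operatorname{Aut}(X,\mathbb P)$.*

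*Proof.* For a permutation $\rho$ of $G$, put $c(\rho)^2:=\sum_h\|\psi(\rho h)-\psi(h)\|^2$. If $\rho_j\to\mathrm{id}$ pointwise and $c(\rho_j)\to0$, then $\rho_j\to\mathrm{id}$ in $\operatorname{Aut}(X,\mathbb P)$. This follows from (1-2) by testing on bounded functions of finitely many coordinates.

For an orbit $O=\langle k\rangle h$, let $k_O$ act as $k$ on $O$ and trivially elsewhere. Then $k$ is a limit of finite products of the $k_O$. So it suffices to approximate $k_O$ for an infinite orbit $O$. Write $h_i:=k^ih$.

*Claim.* For all $J$ and $\epsilon>0$, there are $i>J$, $i'<-J$ and distinct points $h_i=g_0,g_1,\dots,g_r=h_{i'}$ with $g_1,\dots,g_{r-1}\notin O$ and
$$\sum_l\|\psi(g_{l+1})-\psi(g_l)\|^2<\epsilon.$$

We call this sum the energy of the chain. Granting the claim, consider the cycle $\sigma=(h_{i'},h_{i'+1},\dots,h_i,g_1,\dots,g_{r-1})$. As $J\to\infty$ and $\epsilon\to0$, we have $c(k_O\sigma^{-1})\to0$. The chains constructed below can moreover be taken outside any given finite set, so that $\sigma\to k_O$ pointwise. This proves the proposition.

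To prove the claim, recall that an infinite finitely generated amenable group is either one-ended or virtually cyclic.

*Case 1: $k$ lies in a one-ended finitely generated subgroup $H$.* Join $g\in Hh$ to $sg$, where $s$ runs over a finite symmetric generating set of $H$. The total energy of the edges is finite. Remove a finite set containing $\{h_i\mid|i|\le J\}$, so large that the remaining edges have energy less than $\epsilon$. Both tails of $O$ meet the unique infinite component of the remaining graph. A shortest path in that graph between the two tails is the required chain.

*Case 2: there is no such subgroup, and $[G:\langle k\rangle]=\infty$.* All but finitely many orbits $\langle k\rangle h'$ satisfy $\sum_i\|\psi(k^{i+1}h')-\psi(k^ih')\|^2<\epsilon/2$. Take one different from $O$ and put $s:=h'h^{-1}$. The group $\langle k,s\rangle$ is virtually cyclic, so $sk^ds^{-1}=k^{\pm d}$ for some $d\ge1$. Go from $h_{di}$ to $sh_{di}=k^{\pm di}h'$, then along $\langle k\rangle h'$ to $sh_{-di}$, and then to $h_{-di}$. The energies of the first and last steps tend to $0$ as $i\to\infty$, because $c(s)<\infty$.

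*Case 3: $[G:\langle k\rangle]<\infty$.* We show that $r=1$ works. Otherwise $\|\psi(h_i)-\psi(h_{i'})\|^2\ge\epsilon$ for all $i>J$ and $i'<-J$. Then $c(k^l)^2\ge\epsilon(|l|-2J-1)$, and hence $\sum_ge^{-c(g)^2/2}<\infty$. By (1-2), $\sum_g\sqrt{\omega(g,x)}<\infty$ a.e., contrary to $\mathbb P(\mathcal C)>0$. ∎

*Proof of Theorem C.* Passage to the Maharam extension is weakly continuous. So, by Proposition 5.1, every $\mathcal S$-invariant function on $\mathcal C\times\mathbb R$ is $G$-invariant.

Conversely, let $Y$ be ergodic and let $F\in L^\infty(\mathcal C\times Y\times\mathbb R)^G$. By Theorem 3.3, $F(\cdot,y,\cdot)$ is $\mathcal S$-invariant for a.e. $y$, and hence $G$-invariant. It follows that $F(x,gy,t)=F(x,y,t)$, so $F$ does not depend on $y$. Thus
$$L^\infty(\mathcal C\times Y\times\mathbb R)^G=L^\infty(\mathcal C\times\mathbb R)^{\mathcal S}.\qquad∎$$

*Proof of Corollary D.* Locally finite groups have such actions by [BjKoVa, Proposition 3.6].

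Conversely, take an ergodic action of type $II_\infty$ and put $p(g):=\mu_g(\{1\})$. The action is non-atomic and conservative. By Theorem C, the $\mathcal S$-action is ergodic and not of type $III$. A theorem of Strătilă and Voiculescu ([StVo, Theorem 1.2]; see [BjKoVa, §2.3]) then provides $\lambda\in(0,1)$ and a set $I\subset G$ with infinite complement such that
$$\sum_{g\in I}\min(p(g),1-p(g))+\sum_{g\notin I}(p(g)-\lambda)^2<\infty.$$
The set $I$ is infinite, since otherwise the action would be of type $II_1$. Nonsingularity gives $|gI\triangle I|<\infty$ for all $g$. So $G$ has more than one end.

Such a group is locally finite or splits over a finite subgroup [DiDu, Theorem IV.6.10]. In the latter case, amenability forces $G$ to have a normal cyclic subgroup $\langle k\rangle$ of finite index. Each tail of a $\langle k\rangle$-orbit lies eventually inside $I$ or eventually outside $I$. By Case 3 above, the two tails of an orbit behave alike. So $I$ differs by a finite set from a union $I'$ of cosets of $\langle k\rangle$. Each $gI'\triangle I'$ is then a finite set and a union of infinite cosets, hence empty. Thus $I'$ is $\emptyset$ or $G$, a contradiction. ∎

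## 6. Bernoulli actions of free groups with prescribed associated flow

Let $H$ be a finitely generated free group and let $p:H\to\mathbb Q\cap(0,1)$. Equip $X_H:=\{0,1\}^H$ with the product measure such that $\mathbb P(x_h=1)=p(h)$. We call $(H,p)$ *admissible* if

- $p$ takes each value $1/q$, $q\ge2$, infinitely often;
- the Bernoulli action is nonsingular and $\sum_{h\in H}\mathbb E\sqrt{\omega(h,\cdot)}<\infty$.

An admissible action is totally dissipative. Since $H$ is torsion-free, it is free and has a fundamental domain. A set is *wandering* if its translates are pairwise disjoint.

Every cylinder has rational measure. Using fresh coordinates with $p=1/q,1/(q-1),\dots,1/2$, it can be split into any number $q$ of cylinders of equal measure.

Admissible pairs exist. Take $H=\mathbb Z$ and $p(i)=1/2$ for $i\le0$. For $i>0$, let $p(i)$ move through $\mathbb Q\cap(0,1/3]$, visiting each $1/q$ with $q\ge3$ infinitely often, and so slowly that $c(1)<\infty$. Then $c(l)^2\ge\mathrm{const}\cdot|l|$, and (1-2) gives the summability.

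An *extension* of $(H,p)$ is an admissible pair $(H',p')$ such that $H$ is a free factor of $H'$, $p'\restriction H=p$, and $p'(hg)=p'(g)$ for $h\in H$ and $g\notin H$. The projection $X_{H'}\to X_H$ is then measure preserving and $H$-equivariant, and it preserves $\omega(h,\cdot)$. We use it to regard sets and functions on $X_H$ as living on $X_{H'}$. An extension of an extension is an extension.

### Gluing two sets

**Lemma 6.1.** *Let $(H,p)$ be admissible and let $\Delta\subset X_H$ be wandering. Let $A,A'\subset\Delta$ be disjoint, with $\mathbb P(A')=r\,\mathbb P(A)>0$ and $r\in\mathbb Q$. For each $\epsilon>0$ there is an extension $(H',p')$ such that:*

1. *$\Delta\setminus A'$ contains an $H'$-wandering set of measure greater than $\mathbb P(\Delta\setminus A')-\epsilon$;*
2. *some subset of $A$ of measure greater than $\mathbb P(A)-\epsilon$ has a one-to-one map into $A'$, given piecewise by elements of $H'$, with Radon–Nikodym derivative identically $r$.*

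*Proof.* Let $U_h$ be the Koopman operators and put
$$\Gamma(f,f'):=\sum_{h\in H\setminus\{e\}}\langle U_hf,f'\rangle,$$
identifying sets with their indicators. By admissibility, $\Gamma$ is given by a finite symmetric measure on $X_H^2$ with absolutely continuous marginals. Also $\Gamma(\Delta,\Delta)=0$.

*Choice of cylinders.* Fix a small $\delta>0$. Approximate $A$ and $A'$ within $\delta$ by disjoint clopen sets $A_1$ and $A_1'$ with $\mathbb P(A_1')=r\,\mathbb P(A_1)$. We do this so closely that $\Delta_1:=\Delta\cup A_1\cup A_1'$ satisfies $\Gamma(\Delta_1,\Delta_1)<\delta^2$.

Split $A_1$ and $A_1'$ into the same number of cylinders $C_i$ and $C_i'$, with $\mathbb P(C_i')=r\,\mathbb P(C_i)$. Those of these cylinders $C$ that violate
$$\Gamma(C,\Delta_1)\le\delta\,\mathbb P(C)\tag{6-1}$$
have total measure less than $\delta$. Discard the pairs containing them. The remaining pairs, indexed by $i=1,\dots,N$, approximate $A$ and $A'$ within $O(\delta)$. Here and below, the implied constants depend only on $r$.

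*The extension.* Let $H'$ be obtained from $H$ by adding free generators $s_1,\dots,s_N$. Put $\Sigma:=\{s_i^{\pm1}\}$, $C_{s_i}:=C_i$ and $C_{s_i^{-1}}:=C_i'$. Fix a small rational $\theta>0$.

For $t\in\Sigma$, change $p$ at the coordinates that define $C_t$ to obtain $p_t:H\to\mathbb Q\cap(0,1)$ whose product measure $\mathbb P_t$ satisfies $\mathbb P_t(C_t)=1-\theta$. Put $v_t:=\sqrt{d\mathbb P_t/d\mathbb P}$. Then
$$v_t\to1_{C_t}/\sqrt{\mathbb P(C_t)}\quad\text{uniformly as }\theta\to0.\tag{6-2}$$

Set $p':=p$ on $H$. Set $p'(g):=p_t(h)$ if the reduced word for $g$ ends in $th$, where $t\in\Sigma$ and $h\in H$. Left multiplication by $H$ preserves $p'$ outside $H$. Left multiplication by $t\in\Sigma$ changes $p'$ only at finitely many points, all in $H\cup t^{-1}H$. So the $H'$-action is nonsingular and
$$\sqrt{\omega(t,x)}=v_t(x)/v_{t^{-1}}(tx).$$

The set $C_i\cap s_i^{-1}C_i'$ has measure $(1-\theta)\mathbb P(C_i)$, and $\omega(s_i,\cdot)=r$ on it. Apply $s_i$ on this set, and keep the points of $A$ that are mapped into $A'$. This gives (2).

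*Summation over $H'$.* Let $g=h_lt_lh_{l-1}\cdots t_1h_0$ be reduced, with $l\ge1$, $h_i\in H$ and $t_i\in\Sigma$. Thus $h_i\ne e$ whenever $t_{i+1}=t_i^{-1}$. For bounded $f\ge0$ on $X_H$, we claim that
$$\langle U_gf,f\rangle=\langle U_{h_0}f,v_{t_1}\rangle\prod_{i=1}^{l-1}\langle U_{h_i}v_{t_i^{-1}},v_{t_{i+1}}\rangle\cdot\langle U_{h_l}v_{t_l^{-1}},f\rangle.\tag{6-3}$$

Indeed, the left-hand side is $\int f(x)f(gx)\sqrt{d\mathbb P\,d(\mathbb P\circ g)}$, which factorizes over the left cosets of $H$. Put $g_0:=e$ and $g_i:=t_ih_{i-1}\cdots t_1h_0$. Outside the cosets $g_i^{-1}H$, $0\le i\le l$, multiplication by $g$ does not cancel the last $\Sigma$-letter, so $p'(g\,\cdot)=p'$ there. At the point $g_i^{-1}h$, the functions $p'$ and $p'(g\,\cdot)$ take the values $p_{t_i^{-1}}(h)$ and $p_{t_{i+1}}(h_ih)$. Here $p$ replaces $p_{t_i^{-1}}$ when $i=0$ and replaces $p_{t_{i+1}}$ when $i=l$. These $l+1$ cosets give the factors in (6-3).

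Define a $\Sigma\times\Sigma$ matrix $K$ and a vector $\xi_f$ by
$$K(t,t'):=\Gamma(v_t,v_{t'})+1_{t\ne t'}\langle v_t,v_{t'}\rangle,\qquad\xi_f(t):=\langle f,v_t\rangle+\Gamma(f,v_t).$$
Let $J$ be the permutation matrix of $t\mapsto t^{-1}$. Summing (6-3), we obtain
$$\sum_{g\in H'\setminus H}\langle U_gf,f\rangle=\sum_{l\ge1}\langle J(KJ)^{l-1}\xi_f,\xi_f\rangle.\tag{6-4}$$

By (6-2), $K(t,t')\to\Gamma(C_t,C_{t'})/\sqrt{\mathbb P(C_t)\mathbb P(C_{t'})}$ as $\theta\to0$. The limit matrix has norm at most $\delta$, by (6-1) and the Schur test with weights $\sqrt{\mathbb P(C_t)}$. So $\|K\|\le2\delta<1/2$ for small $\theta$. Taking $f=1$ in (6-4), we see that $(H',p')$ is admissible.

Now let $f$ be the indicator of $\Delta_2:=\Delta\setminus(A'\cup\bigcup_iC_i')$. In the limit $\theta\to0$, the vector $(\langle f,v_t\rangle)_t$ has norm at most $1$ and is supported on $\{s_1,\dots,s_N\}$. Hence it is orthogonal to its image under $J$. By (6-1), the limit of $(\Gamma(f,v_t))_t$ has norm at most $\delta$. Therefore (6-4) is $O(\delta)$ for small $\theta$. Since $\Gamma(\Delta_2,\Delta_2)=0$, we get
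$$\sum_{g\in H'\setminus\{e\}}\int_{\Delta_2\cap g^{-1}\Delta_2}\sqrt{\omega(g,x)}\,d\mathbb P(x)=O(\delta).$$

Remove from $\Delta_2$ every $x$ for which $gx\in\Delta_2$ and $\omega(g,x)\ge1$ for some $g\ne e$. The removed set has measure $O(\delta)$. The remainder is wandering, because $\omega(g,x)\,\omega(g^{-1},gx)=1$. This gives (1). ∎

### Forgetting everything except a label

An *$H$-label* is a measurable map $(v,\tau)$ from $X_H$ to the product of a finite set with $\mathbb R$ such that
$$v(hx)=v(x),\qquad\tau(hx)=\tau(x)+\log\omega(h,x).$$
For an admissible pair, a label can be prescribed arbitrarily on a wandering set. Let $\mathcal I_H$ denote the $\sigma$-algebra of $H$-invariant subsets of $X_H$.

**Lemma 6.2.** *Let $(H,p)$ be admissible, let $(v,\tau)$ be an $H$-label, let $\mathcal Q$ be a finite partition of $X_H$, and let $\epsilon>0$. There are an extension $(H',p')$ and an $H'$-label $(v',\tau')$ such that*

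1. *$\mathbb P(v'=v,\ |\tau'-\tau|<\epsilon)>1-\epsilon$;*
2. *$\sum_{Q\in\mathcal Q}\|\mathbb P(Q\mid\mathcal I_{H'})-\mathbb P(Q\mid v')\|_1<\epsilon$.*

*Proof.* Let $\Delta$ be a fundamental domain and let $\delta:=\epsilon/10$. Adding to $\tau$ an invariant function of modulus less than $\epsilon$, we may assume that $e^\tau$ is rational on $\Delta$. We will make $\tau'$ equal to this modified $\tau$ on a large set.

For $x\in\Delta$, define a vector $u(x)\in\ell^1(\mathcal Q)$ by $u_Q(x):=\sum_h\omega(h,x)1_Q(hx)$. Its norm is at least $1$. Partition $\Delta$ into countably many cells on which $v$ and $\tau$ are constant and $u$ oscillates by less than $\delta$.

Keep finitely many cells and cut them into small pieces, discarding small remainders. We obtain disjoint sets $A_1,\dots,A_N$ such that $e^{-\tau(A_i)}\mathbb P(A_i)$ does not depend on $i$ and $\mathbb P(H\bigcup_iA_i)>1-\delta$. For each value of $v$ that occurs, call one of the pieces with this value the *base*.

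Apply Lemma 6.1 successively to all pairs $(A,A')$, where $A$ is a base and $A'$ is another piece with the same value of $v$. The ratio is $r=e^{\tau(A')-\tau(A)}\in\mathbb Q$. Before each application, intersect both sets with the current wandering set and trim one of them to restore the ratio $r$.

There are finitely many steps, and their errors can be made as small as we wish. At the end, intersect the wandering set with the bases and, on each base, with the domains of the maps obtained. We get an extension $(H',p')$, an $H'$-wandering set $\Delta'$, and maps
$$\gamma_i:\Delta'\cap\{v=v(A_i)\}\to A_i$$
with the following properties. Each $\gamma_i$ is given piecewise by elements of $H'$ and has derivative $e^{\tau(\gamma_ix)-\tau(x)}$. It is the identity if $A_i$ is a base. The set $X':=H\bigcup_i\operatorname{Im}\gamma_i$ has measure greater than $1-\delta$.

Let $(v',\tau')$ be an $H'$-label equal to $(v,\tau)$ on $\Delta'$. Then it equals $(v,\tau)$ on $X'$, which proves (1).

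The conditional measure on an orbit $H'x$ gives to $gx$ a mass proportional to $\omega(g,x)$. For $x\in\Delta'$, we have $H'x\cap X'=\bigsqcup_iH\gamma_ix$, where $i$ runs over the pieces with $v(A_i)=v(x)$. So the distribution of $\mathcal Q$ on $H'x\cap X'$ is the normalization of the vector $\sum_ie^{\tau(A_i)}u(\gamma_ix)$. It lies within $2\delta$ of a probability vector that depends only on $v(x)$.

Since $\mathbb P(X')>1-\delta$, the vector $(\mathbb P(Q\mid\mathcal I_{H'}))_Q$ is within $4\delta$ in $L^1$ of a function of $v'$. Hence it is within $8\delta$ of its conditional expectation given $v'$, and (2) follows. ∎

### Realization of flows

Consider a Bratteli diagram with a single root and finite vertex sets $V_n$, all reachable from the root. Assign positive transition probabilities $\pi(d)$ to its edges $d$. Let $\nu$ be the Markov measure on the space $Y$ of infinite paths $y=(y_n)_{n\ge1}$, and put $\ell_n(y):=\sum_{i\le n}\log\pi(y_i)$.

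The Maharam extension of the tail equivalence relation identifies $(y,t)$ with $(y',t+\ell_n(y')-\ell_n(y))$ whenever $y_i=y_i'$ for all $i>n$. Let $\mathcal A\subset L^\infty(Y\times\mathbb R)$ be the algebra of invariant functions, equipped with the translation flow.

**Fact 1.25′.** *Every ergodic nonsingular flow is isomorphic to the flow on some $\mathcal A$.*

Indeed, it is the associated flow of an ergodic nonsingular transformation [Kr], and such a transformation is orbit equivalent to a Markov odometer [DoHa].

**Theorem 6.3.** *For every $(Y,\nu)$ as above, ergodic or not, there is a free conservative amenable nonsingular Bernoulli action of $\mathbb F_\infty$ on two symbols whose associated flow is isomorphic to the flow on $\mathcal A$.*

*Proof.* We construct successive extensions $(H_n,p_n)$ and $H_n$-labels $(v_n,\tau_n)$ with $v_n\in V_n$. Start with any admissible pair and any label with values in $V_0\times\mathbb R$.

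Suppose that stage $n-1$ is complete. The $\sigma$-algebra $\mathcal I_{H_{n-1}}$ is non-atomic. By Lyapunov's convexity theorem, there is an $H_{n-1}$-invariant random edge $d_n(x)$, starting at $v_{n-1}(x)$, whose conditional law given all the earlier $v_i$ and $d_i$ is $\pi$. Then
$$\big(\operatorname{end}(d_n),\ \tau_{n-1}+\log\pi(d_n)\big)$$
is an $H_{n-1}$-label. Apply Lemma 6.2 to it, with parameters $\epsilon_n$ and $\mathcal Q_n$, to obtain stage $n$. We choose the parameters inductively so that:

- $\epsilon_n\le2^{-n}$ and $\sum_{i>n}\epsilon_i<\frac14\min_{v\in V_n}\mathbb P(v_n=v)$;
- the atoms of $\mathcal Q_n$ have measure at most $\epsilon_n/|V_n|$;
- outside a set of measure $\epsilon_n$, the function $\tau_{n-1}+\log\pi(d_n)$ is within $\epsilon_n$ of a $\mathcal Q_n$-measurable function;
- the $\mathcal Q_n$ increase, and each coordinate of each $X_{H_i}$ is eventually $\mathcal Q_n$-measurable.

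Let $G:=\bigcup_nH_n$, and equip $X:=\{0,1\}^G$ with the product measure defined by the $p_n$. The $G$-action is nonsingular and free. Its orbit relation is an increasing union of type $I$ relations, so the action is amenable.

*Claim A.* The action is conservative.

For $x\in Q$ we have $\mathbb P(Q\mid\mathcal I_{H_n})(x)\ge1/\sum_{h\in H_n}\omega(h,x)$. By Lemma 6.2(2),
$$\mathbb E\,\frac1{\sum_{h\in H_n}\omega(h,\cdot)}\le\sum_{Q\in\mathcal Q_n}\mathbb E\big[\mathbb P(Q\mid\mathcal I_{H_n})^2\big]\le\epsilon_n+\sum_{Q\in\mathcal Q_n}\mathbb E\big[\mathbb P(Q\mid v_n)^2\big]\le2\epsilon_n.$$
This proves the claim. In particular, the $H_n$ do not stabilize, so $G\cong\mathbb F_\infty$.

Let $\Omega_n:=\{v_i=\operatorname{end}(d_i)\text{ for all }i>n\}$. These sets increase to $X$. On $\Omega_n$, the sequence $(d_i)_{i>n}$ is a path from $v_n$. Take the least $n$ with $x\in\Omega_n$ and prefix a fixed path from the root to $v_n(x)$. This defines $y(x)\in Y$. By the Borel–Cantelli lemma, the limit
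$$\varphi(x):=\lim_n\big(\tau_n(x)-\ell_n(y(x))\big)$$
exists a.e. Put $\Pi(x,t):=(y(x),\,t-\varphi(x))$.

*Claim B.* The map $f\mapsto f\circ\Pi$ is a normal flow-equivariant embedding of $\mathcal A$ into $L^\infty(X\times\mathbb R)^G$.

Let $\nu_v$ be the Markov measure on the paths from $v\in V_n$. By the choice of the $d_i$, the image of $\mathbb P\restriction(\Omega_n\cap\{v_n=v\})$ under $(d_i)_{i>n}$ is at most $\mathbb P(v_n=v)\,\nu_v$. Hence the law of $y(x)$ is absolutely continuous with respect to $\nu$. So the map is well defined and normal.

The same image has total mass at least $\frac34\mathbb P(v_n=v)$. A non-null tail set has $\nu_v$-measure greater than $1/2$ for some $v$, so its preimage under $y$ is non-null. Applying this to the tail set $\{y\mid f(y,\cdot)\ne0\}$ proves injectivity.

For $g\in G$ and large $n$, we have $d_n(gx)=d_n(x)$ and $\log\omega(g,x)=\tau_n(gx)-\tau_n(x)$. Therefore $\Pi$ maps each $G$-orbit into one equivalence class. It commutes with translations in $t$, and the claim follows.

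*Claim C.* This embedding is onto.

By convolution along the flow, it suffices to consider an invariant $F:X\times\mathbb R\to[0,1]$ that is uniformly Lipschitz in $t$. Convergence below is in $L^1$, with the measure $\frac12e^{-|t|}dt$ on $\mathbb R$.

Let $F_n$ be obtained from $F$ by integrating out the coordinates outside $H_n$. Then $F_n\to F$. Moreover, $F_n$ is $H_n$-invariant, because $H_n$ preserves the measure on those coordinates. So
$$F_n(x,t)=\Psi_n(o_n(x),\,t-\tau_n(x)),$$
where $o_n(x)$ is the $H_n$-orbit of $x_{H_n}$. Up to errors tending to $0$ in measure, both $F_n(x,\cdot)$ and $\tau_n(x)$ are functions of the atom $\mathcal Q_n(x)$.

Let $x'$ be a conditionally independent copy of $x$ given $v_n$. By Lemma 6.2(2), the laws of $(o_n(x),\mathcal Q_n(x))$ and $(o_n(x'),\mathcal Q_n(x))$ differ by at most $\epsilon_n$ in total variation. As the $\Psi_n$ are uniformly bounded and uniformly Lipschitz, it follows that
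$$\Psi_n(o_n(x'),\,t-\tau_n(x))-F(x,t)\to0.$$

By Fubini's theorem, we may fix one $x'$ for each value of $v_n$. This gives uniformly Lipschitz functions $f_n$ on $V_n\times\mathbb R$ with $f_n(v_n(x),t-\tau_n(x))\to F(x,t)$. Put
$$\bar f_n(y,t):=f_n(\operatorname{end}(y_n),\,t-\ell_n(y)).$$
Since $\tau_n-\ell_n\circ y\to\varphi$, we have $\bar f_n\circ\Pi\to F$, and the convergence holds a.e. along a subsequence. Each $\bar f_n$ is invariant under the identifications that change only the first $n$ edges. So the upper limit of the $\bar f_n$ along this subsequence belongs to $\mathcal A$, and its image is $F$. ∎

*Proof of Theorem E.* The invariant functions of an action are the fixed points of its associated flow. So (2) follows from Theorem 6.3 and the fact preceding it.

For (1), take the binary tree as the diagram, with $\pi=1/2$. Its tail relation is trivial, so $\mathcal A=L^\infty(Y\times\mathbb R)$. The resulting conservative Bernoulli action satisfies $L^\infty(X)^G\cong L^\infty(Y,\nu)$, which is non-atomic. ∎

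*Remark 6.4.* The conclusion of Theorem A fails already for $\mathbb F_2=\langle a,b\rangle$. Let $W$ be the set of reduced words ending in $b$, so that $aW=W$ and $bW=W\setminus\{b\}$. Let $p=1/2$ outside $W$, and let $p$ take summable values in $(0,1)$ on $W$. The Bernoulli action is nonsingular and $B_0=\{0,1\}$.

The set $A:=\{x\mid x_W=0\}$ has positive measure, and $a$ preserves $\mathbb P\restriction A$. So the action is not totally dissipative. On the other hand, every translate of $W$ contains $b$ or $ab$. Hence $\mathbb F_2A$ misses the cylinder $\{x_b=x_{ab}=1\}$, and the action is not ergodic.

We do not know whether a finitely generated group can have a *conservative* non-ergodic Bernoulli action. Our proof of Theorem B does not cover non-unimodular groups, because Theorem 2.1 uses the trace.

## References

- [AlPi] D. Aldous, J. Pitman, *On the zero-one law for exchangeable events*, Ann. Probab. 7 (1979).
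- [AvKo] N. Avraham-Re'em, Z. Kosloff, *Asymmetry of $\ell^2$-cohomology via skewed Følner geometry*, arXiv:2605.12360.
- [AvPe1] N. Avraham-Re'em, G. Peterzil, *The Hopf decomposition of locally compact group actions*, arXiv:2406.17137.
- [AvPe2] N. Avraham-Re'em, G. Peterzil, *Uncountable hyperfiniteness and the random ratio ergodic theorem*, arXiv:2409.02781.
- [BeVa1] T. Berendschot, S. Vaes, *Nonsingular Bernoulli actions of arbitrary Krieger type*, arXiv:2005.06309.
- [BeVa2] T. Berendschot, S. Vaes, *Bernoulli actions of type $III_0$ with prescribed associated flow*, arXiv:2106.02471.
- [BjKoVa] M. Björklund, Z. Kosloff, S. Vaes, *Ergodicity and type of nonsingular Bernoulli actions*, Invent. Math. 224 (2021); arXiv:1901.05723.
- [Da1] A. I. Danilenko, *Weak mixing for nonsingular Bernoulli actions of countable amenable groups*, Proc. Amer. Math. Soc. 147 (2019).
- [Da2] A. I. Danilenko, *Krieger's type for ergodic nonsingular Poisson actions of non-(T) locally compact groups*, arXiv:2105.06164.
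- [DaKo] A. I. Danilenko, Z. Kosloff, *Krieger's type of nonsingular Poisson suspensions and IDPFT systems*, arXiv:2010.00405.
- [DaKoRo] A. I. Danilenko, Z. Kosloff, E. Roy, *Nonsingular Poisson suspensions*, arXiv:2002.02207.
- [DiDu] W. Dicks, M. J. Dunwoody, *Groups acting on graphs*, Cambridge Univ. Press, 1989.
- [DoHa] A. H. Dooley, T. Hamachi, *Nonsingular dynamical systems, Bratteli diagrams and Markov odometers*, Israel J. Math. 138 (2003).
- [Ka] S. Kakutani, *On equivalence of infinite product measures*, Ann. of Math. 49 (1948).
- [Ko] Z. Kosloff, *Proving ergodicity via divergence of ergodic sums*, arXiv:1802.07780.
- [Kr] W. Krieger, *On ergodic flows and the isomorphism of factors*, Math. Ann. 223 (1976).
- [KyPeVa] D. Kyed, H. D. Petersen, S. Vaes, *$L^2$-Betti numbers of locally compact groups and their cross section equivalence relations*, Trans. Amer. Math. Soc. 367 (2015); arXiv:1302.6753.
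- [LaPe] G. Last, M. Penrose, *Lectures on the Poisson process*, Cambridge Univ. Press, 2017.
- [PeTh] J. Peterson, A. Thom, *Group cocycles and the ring of affiliated operators*, Invent. Math. 185 (2011).
- [StVo] Ş. Strătilă, D. Voiculescu, *On a class of KMS states for the unitary group $U(\infty)$*, Math. Ann. 235 (1978).
- [Ta] Y. Takahashi, *Absolute continuity of Poisson random fields*, Publ. Res. Inst. Math. Sci. 26 (1990).
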